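\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\MO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\PP}{\mathbb P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\edim}{edim}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
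\DeclareMathOperator{\End}{End}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1.} \emph{#2}}

\title[Multiple curves and flops]
{Multiple rational curves and flops in mixed characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a flopping contraction with one-dimensional fibres from a regular
excellent scheme of any dimension. We show that its flop exists and is regular,
and that smoothness over a base is preserved. Mixed characteristic and imperfect
residue fields are allowed. Existence and derived equivalence also hold for
complete intersection singularities, provided that no contracted curve lies in
the singular locus. As an application, we extend the theory of minimal regular
models of curves to bases of any dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a theorem of Koll\'ar, a flop of a complex terminal threefold does not change
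its singularities \cite[Theorem 2.4]{Kol89}. Tanaka showed that the flop of a
smooth threefold over an algebraically closed field of positive characteristic
exists and is smooth \cite[Theorem 1.1]{Tan23}. We remove the base field and the
bound on the dimension from Tanaka's theorem, and we allow singularities.
For a morphism $\psi:Y\to Z$, consider the following condition.
\begin{enumerate}
\item[$(\star)$] The fibres of $\psi$ have dimension at most one, $Y$ is a local
complete intersection (lci), and $Y$ is regular at the generic point of every
curve in a fibre of $\psi$.
\end{enumerate}
Every flopping contraction of a regular three-dimensional scheme satisfies $(\star)$.

\begin{thm}[Subsection \ref{ss-flop}]\label{main-flop}
Let $Z$ be a normal integral excellent scheme with a dualising complex.
Let $\psi:Y\to Z$ be a flopping contraction satisfying $(\star)$, and let $L$ be
a $\psi$-ample invertible sheaf.
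\begin{enumerate}
\item The flop $Y^+\to Z$ of $\psi$ with respect to $L$ exists. Its fibres have
dimension at most one, and $Y^+$ is lci.
\item $Y^+$ is regular if and only if $Y$ is regular.
\item If $Z$ is of finite type over a noetherian scheme $B$ and $Y$ is smooth
over $B$, then $Y^+$ is smooth over $B$.
\item If $Z$ has an ample invertible sheaf, then $D^b(Y)\simeq D^b(Y^+)$.
\end{enumerate}
\end{thm}

Nothing is assumed about the residue fields or the relative Picard number.
If any one of the three conditions in $(\star)$ is dropped, then (1) and (2)
both fail, already for complex fourfolds (Examples \ref{e-toric} and \ref{e-sing}).

The proofs of Koll\'ar and Tanaka produce a formal isomorphism between the two
sides of the flop. In mixed characteristic there need not be such an
isomorphism, even for regular threefolds (Example \ref{e-mixed}).
We deduce (2) and (3) from the derived equivalence instead.

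Theorem \ref{main-flop} gives a version of the theory of Lichtenbaum and
Shafarevich \cite{Lic68} over bases of any dimension. A \emph{minimal model} of
$Y$ over $B$ is a $\mathbb Q$-factorial terminal scheme, projective over $B$ and
birational to $Y$ over $B$, whose canonical divisor is nef over $B$.

\begin{thm}[Subsection \ref{ss-minimal}]\label{main-minimal}
Let $B$ be an excellent scheme with a dualising complex and an ample invertible
sheaf. Let $Y\to B$ be a projective surjection from a regular integral scheme,
with fibres of dimension at most one. Assume that $K_Y$ is nef on the generic fibre.
\begin{enumerate}
\item There is a birational $B$-morphism from $Y$ to a regular minimal model.
\item Every minimal model of $Y$ over $B$ is regular. Any two of them are
connected by finitely many flops and are derived equivalent.
\end{enumerate}
\end{thm}

Both theorems rest on the next one, in which $\psi$ need not be small.

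\begin{thm}[Subsection \ref{ss-van}]\label{main-double}
Let $\psi:Y\to Z$ be a projective birational morphism of normal integral
excellent schemes with dualising complexes. Assume $(\star)$, and assume that
$K_Y$ is $\psi$-numerically trivial. Then $R^1\psi_*\MO_Y=0$ and $Z$ is lci.
If $Y$ has hypersurface singularities and $\dim\psi^{-1}(P)=1$, then
$\MO_{Z,P}$ is a hypersurface singularity of multiplicity two.
\end{thm}

For terminal threefolds over algebraically closed fields, the double point
property goes back to Reid \cite{Rei83} in characteristic zero and is
\cite[Theorem 1.2]{Tan23} in positive characteristic. Flops of smooth
arithmetic models of K3 surfaces were constructed in \cite{LM18}.
The existence theorems for complex klt varieties \cite{BCHM10} and for klt
threefolds with residue characteristics different from $2,3,5$ \cite{BMP23} do
not address regularity. Derived equivalence for complex threefolds is due to
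Bridgeland \cite{Bri02} and Chen \cite{Che02}. Van den Bergh extended it to
one-dimensional fibres in any dimension, in characteristic zero and under the
\emph{assumption} that $Z$ has canonical hypersurface singularities of
multiplicity at most two \cite[Theorem C]{VdB04}. The same assumption is made
in \cite{BB22}.

\subsection{Outline of the proofs}

We work over a local ring $R$ of $Z$, with closed fibre $F$. Since the dimension
is unrestricted, we may add variables. This makes the residue field
algebraically closed without destroying regularity (Lemma \ref{l-split}).
It also presents $Y$ as a complete intersection in a regular scheme $\cY$ whose
reduction modulo $p$ is regular too (Proposition \ref{p-deform}).

The central statement is that $F$ is curvilinear at its generic points
(Theorem \ref{t-curv}). We reduce to the case $F_{\rm red}=\PP^1$ and build $F$
from $\PP^1$ by adding one copy of $\MO(-1)$ at a time. A failure of the
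statement yields a curvilinear subscheme $D$ to which two copies can be added
at once. There are two cases.
\begin{enumerate}
\item[(I)] If $D$ has embedding dimension at most three everywhere, then a
weighted filtration of $\MO_Y$ has Euler characteristic growing too slowly for
$F$ to be contractible (Proposition \ref{p-volume}).
\item[(II)] Otherwise we pinch a subscheme of $D$ to a curve of genus one,
deform it, and undo the pinching (Proposition \ref{p-splitting}). This gives a
simpler fibre with a point of embedding dimension at least four. Induction and
an argument with elliptic singularities exclude it (Proposition \ref{p-edim}).
\end{enumerate}
Linkage then shows that the base of $\cY$ is a double point. We flop $\cY$ by
an involution and cut back down to obtain $Y^+$.

Several ideas are borrowed. The involution is Koll\'ar's \cite{Kol89}, and the
vector bundles and their use across a flop are Van den Bergh's \cite{VdB04}.
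Generic hyperplane sections and elliptic singularities are used as in
\cite{Tan23}. Counting Euler characteristics of weighted neighbourhoods of a
curve goes back to Mori \cite{Mor88}, and was applied to exceptional curves by
Ando and Nakayama. Our filtrations of multiple curves are those of \cite{BF86},
and undoing the pinching is an unprojection \cite{KuM83}. The proof of
Theorem \ref{main-minimal} follows Ando \cite{And85} and Kawamata \cite{Kaw08},
with a variant of Shokurov's difficulty.

\section{Preliminaries}

\subsection{Notation}

\begin{enumerate}
\item Schemes are noetherian and separated. $D^b(X)$ is the bounded derived
category of coherent sheaves. $I_D$ is the ideal of a closed subscheme $D$.
\item A scheme is \emph{lci} if its local rings are complete intersections.
It has \emph{hypersurface singularities} if moreover $\edim\le\dim+1$ for its
local rings, where $\edim$ is the embedding dimension.
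\item A \emph{flopping contraction} is a projective birational morphism
$\psi:Y\to Z$ of normal integral schemes whose exceptional locus has codimension
at least two and for which $K_Y$ is $\psi$-numerically trivial. Its \emph{flop}
with respect to a $\psi$-ample $L$ is a small projective birational morphism
$Y^+\to Z$, with $Y^+$ normal, such that the strict transform of some negative
power of $L$ is invertible and ample over $Z$. It is unique if it exists.
\item A one-dimensional scheme is \emph{generically curvilinear} if its local
rings at the generic points have $\edim\le1$.
\item A vector bundle on $\PP^1$ is \emph{nef} if its summands have degree $\ge0$.
\end{enumerate}

\subsection{Complete intersections}

For a flat local homomorphism $A\to A'$, the ring $A'$ is lci if and only if
$A$ and the closed fibre are lci \cite{Avr75}. We also use the following standard
consequence of the self-duality of Koszul complexes.

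\begin{lem}\label{l-det}
Let $J\subset I$ be ideals of a local ring $A$, generated by regular sequences
$f_1,\dots,f_c$ and $x_1,\dots,x_c$. Write $f_i=\sum a_{ij}x_j$. Then $(J:I)/J$
is free over $A/I$ with basis $\det(a_{ij})$. This gives an isomorphism
\[
\det(J/IJ)\simeq \det(I/I^2)\otimes (J:I)/J,
\]
which is independent of the choices and compatible with localisation.
\end{lem}

\begin{lem}\label{l-Gor}
Let $A$ be a local ring with a multiplicative filtration
$A=I_0\supset\dots\supset I_m\supset I_{m+1}=0$, and put $G_j=I_j/I_{j+1}$.
Assume that $G_0$ is a discrete valuation ring, that $G_1,\dots,G_m$ are free of
rank one over it, and that all products $G_j\otimes G_{m-j}\to G_m$ are
bijective. Then $(0:I_1)=I_m$, and $I_m\subset I_1^2$ if $m\ge2$.
If $\edim A/I_m\le3$, then $A$ is a complete intersection.
\end{lem}

\begin{proof}
The first two claims are immediate. A lift $z$ of a uniformiser of $G_0$ is a
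nonzerodivisor, and the pairings show that $A/z$ has a simple socle. Thus $A$ is
Gorenstein of dimension one. Its embedding dimension is at most two if $m=1$,
and equals that of $A/I_m$ if $m\ge2$. By Serre's theorem, a Gorenstein local
ring of codimension at most two is a complete intersection.
\end{proof}

\begin{lem}\label{l-lift}
Let $X\subset\PP^e_\Lambda$ be a regular closed immersion over a noetherian ring
$\Lambda$, with normal bundle $N$. Let $s=(s_1,\dots,s_c)$ be variables.
Let $\cD\subset\PP^e_{\Lambda[[s]]}$ be a closed subscheme, possibly empty, on
which $s$ is a regular sequence. Assume that $D=\cD\cap V(s)$ lies in $X$ and
that $H^1(X,I_DN)=0$. Then $X$ extends to a closed subscheme
$\mathcal X\supset\cD$ of $\PP^e_{\Lambda[[s]]}$, locally defined by a lift of a
regular sequence defining $X$. If $\cD$ is a constant family, then the
first-order terms of $\mathcal X$ can be any $c$ elements of $H^0(X,I_DN)$.
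\end{lem}

\begin{proof}
Suppose that $\mathcal X$ is constructed modulo $(s)^i$. Its local equations
lift to sections of $I_{\cD}$. The resulting lifts modulo $(s)^{i+1}$ form a
torsor under $I_DN\otimes(s)^i/(s)^{i+1}$, so a global lift exists.
Grothendieck's existence theorem algebraises the limit.
\end{proof}

\begin{lem}\label{l-contract}
Let $Y$ be regular and projective over a complete local ring $R$, with closed
fibre $F$ of dimension at most one. For any set of curves in $F$, there is a
semiample invertible sheaf whose degree vanishes on these curves and on no
other curve in $F$.
\end{lem}

\begin{proof}
On each remaining curve $C$, choose a closed point $y$ lying on no other curve,
and $h\in\m_y$ not vanishing on $C$. As $R$ is henselian,
$\Spec\MO_{Y,y}/h$ is finite over $R$ and is a Cartier divisor on $Y$. Let $H$
be the sum of these divisors. The maps $H^1(Y,iH)\to H^1(Y,(i+1)H)$ are
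surjective, hence bijective for $i\gg0$. So the sections of $\MO_H(iH)$ lift to
$Y$ for $i\gg0$, and $iH$ is free.
\end{proof}

\section{Crepant germs}

\subsection{Basic properties}

\begin{dfn}\label{d-germ}
A \emph{germ} $(R,Y)$ consists of a local ring $(R,\m,k)$ with a dualising
complex and a projective $R$-scheme $Y$, with closed fibre $F$, such that
\begin{enumerate}
\item[(a)] $\dim F=1$, $H^0(Y,\MO_Y)=R$ and $H^1(Y,\MO_Y)=0$;
\item[(b)] $Y$ is lci, and is regular at the generic points of $F$;
\item[(c)] $\omega_Y$ has degree zero on every curve in $F$.
\end{enumerate}
It is \emph{regular} if $Y$ is regular. It is \emph{split} if $R$ is complete and
$k$ is algebraically closed. As $F$ is connected, $\dim\MO_{Y,y}$ is the same for
all closed points $y$. We call it $n$.
\end{dfn}

\begin{rem}\label{r-basic}
We often use three consequences of (a).
\begin{enumerate}
\item $H^1(Y,-)$ is right exact on coherent sheaves. Hence $H^1(G\otimes G')=0$
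whenever $G$ is globally generated and $H^1(G')=0$.
\item Let $t$ be a sequence in $\m$ which is regular on $Y$. Then
$R\Gamma(\MO_Y/t)$ is the Koszul complex of $t$ on $R$. Comparing degrees, we
see that $t$ is regular on $R$ and that $(R/t,V(t))$ satisfies (a).
\item There is $c$ with $H^0(I_F^{j+c})\subset\m^j$ for all $j$, because
$\bigoplus_jH^0(I_F^j)$ is finite over the Rees algebra of $\m$.
\end{enumerate}
\end{rem}

\begin{lem}\label{l-split}
Let $(R,Y)$ be a germ. There is a flat local homomorphism $R\to R'$ such that
$(R',Y'=Y\otimes_RR')$ is a split germ with closed fibre $F\otimes_k\overline k$.
The rings $R$ and $R'$ have the same multiplicity and the same value of
$\edim-\dim$. If $Y$ is regular, or has hypersurface singularities, then the
same holds for $Y'$. The lemma remains true if {\rm(c)} is omitted throughout.
\end{lem}

\begin{proof}
Since $H^1(\MO_F)=0$, there is a finite extension $k_1/k$ such that every reduced
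component of $F\otimes k_1$ is $\PP^1_{k_1}$. Let $R_1$ be the localisation of a
polynomial ring over $R$ at a maximal ideal above $\m$ with residue field $k_1$.
Then $Y_1=Y\otimes R_1$ is essentially smooth over $Y$, so it inherits all the
properties in question. Choose a flat local map $R_1\to R'$ with $R'$ complete
and $R'/\m_{R_1}R'=\overline k$ \cite[$0_{\rm III}$, 10.3.1]{EGA}.

The fibre of $Y'\to Y_1$ over a point $y$ of the closed fibre is
$\Spec k(y)\otimes_{k_1}\overline k$. It is lci of dimension zero, and it is the
spectrum of a field if $y$ is generic. This gives (b). For a closed point $y$ on
a component $C=\PP^1_{k_1}$, the number $\edim\MO_{Y_1,y}-1$ is the minimal
number of generators of $I_{C,y}$. The same is true on $Y'$, so the embedding
dimension is unchanged.

The ring $R'/\m R'$ is regular. Hence dualising complexes pull back, and (c) is
preserved, as is (a). Sending variables $X_i$ to lifts of regular parameters of
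$R'/\m R'$ gives a flat map $R[X]_{(\m,X)}\to R'$ whose closed fibre is a field.
These two rings have the same Hilbert function, which proves the remaining claim.
\end{proof}

\begin{lem}\label{l-basic}
Let $(R,Y)$ be a split germ.
\begin{enumerate}
\item $H^0(\MO_F)=k$, $F$ is Cohen--Macaulay, and every curve in $F$ is $\PP^1$.
\item Let $D\subset F$ be closed with $H^0(\MO_D)=k$. Then $H^1(I_D)=0$, and
$I_D/I_F$ has a filtration with quotients $\MO_C(-1)$ for curves $C\subset F$.
\item A vector bundle on $Y$ which is nef on all curves in $F$ is globally generated.
\item $\omega_Y\simeq\MO_Y$, and $R$ is Gorenstein of dimension $n$.
\end{enumerate}
Only {\rm(4)} uses condition {\rm(c)}.
\end{lem}

\begin{proof}
The sheaves $I_F$ and $\MO_C$ are globally generated, so they have no $H^1$.
This gives (1).

For (2), $H^1(I_D)=0$ because $R\to H^0(\MO_D)$ is surjective. Thus $I_D/I_F$
lies in the category of coherent sheaves on $F$ with $H^0=H^1=0$. This category
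is abelian of finite length, and we determine its simple objects $G$.
Take a closed point $y$ in the support of $G$, and an inclusion $G\subset G'$
with $G'$ pure of dimension one and $G'/G=k(y)$. Then $h^0(G')=1$. The section
generates a subsheaf $\MO_{D'}$ mapping onto $k(y)$, and $D'$ contains a curve
$C\ni y$. The ideal of $y$ in $D'$ has no cohomology, lies in $G$, and maps onto
$\MO_C(-1)$. Hence $G\simeq\MO_C(-1)$.

Let $\mathcal V$ be as in (3), and let $C\subset F$ be a curve. By (2), neither
$\mathcal V\otimes I_C/I_F$ nor $\mathcal V|_F$ has $H^1$. Nakayama's lemma gives
$H^1(\mathcal V)=0$, hence $H^1(I_F\mathcal V)=0$ and $H^1(I_C\mathcal V)=0$.
So the sections of $\mathcal V|_C$ lift, which proves (3).
Applying (3) to $\omega_Y^{\pm1}$ gives $\omega_Y\simeq\MO_Y$. By duality, the
normalised dualising complex of $R$ is $R\Gamma(\omega_Y)[n]=R[n]$.
\end{proof}

\subsection{Deformations}

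\begin{prop}\label{p-deform}
Let $(R,Y)$ be a split germ.
\begin{enumerate}
\item $(R,Y)$ is cut out from a regular split germ $(\cR,\cY)$ by a sequence
$s$ in $\m_{\cR}$ which is regular on $\cY$. A given very ample sheaf on $Y$ can
be made to extend to one on $\cY$. If $\operatorname{char}k=p>0$, then we can
arrange that $p$ is a nonzerodivisor on $\cY$ and $(\cR/p,V(p))$ is a regular
split germ.
\item Assume that $Y$ is regular. Let $D\subset F$ be one-dimensional with
$H^0(\MO_D)=k$, and let $\cD$ be a flat proper $k[[s]]$-scheme with special fibre
$D$. Then $\cD$ embeds in a projective $k[[s]]$-scheme with special fibre $F$
whose geometric generic fibre is the closed fibre of a regular split germ.
\end{enumerate}
\end{prop}

\begin{proof}
Put $V=k$ if $\operatorname{char}k=0$ and $V=W(k)$ otherwise. Write $R$ as a
quotient of a power series ring $\Lambda$ over $V$, and embed $Y$ in
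$\PP=\PP^e_\Lambda$ by the given sheaf. Let $N$ be the normal bundle. For a curve
$C\subset F$, the bundle $N_{C/\PP}$ is nef, being an extension of a trivial
bundle by $N_{C/\PP^e_k}$. By (b), the map $N_{C/\PP}\to N|_C$ is generically
surjective. So $N|_C$ is nef, and $N$ is globally generated.

Let $\cY\subset\PP^e_{\Lambda[[s]]}$ be any extension of $Y$ as in
Lemma \ref{l-lift}, and put $\cR=H^0(\MO_{\cY})$. Nakayama's lemma gives
$H^1(\MO_{\cY})=0$, and the Koszul complex gives $\cR/s=R$. Thus $\cR$ is a
quotient of $\Lambda[[s]]$, and $(\cR,\cY)$ is a split germ with closed fibre $F$.

For (1), take $\cD=\emptyset$ and let the first-order terms generate $N$. At each
closed point, the equations of $\cY$ then have linearly independent linear terms
in $s$. So they are part of a regular system of parameters. This stays true
after adjoining $p$, since $\PP\otimes\mathbb F_p$ is a regular divisor in $\PP$.

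For (2), the embedding $D\subset\PP^e_k$ lifts to $\cD$, because
$H^2(\MO_D)=H^1(\MO_D(1))=0$. We have $H^1(I_DN)=0$ by Lemma \ref{l-basic}(2).
Hence we may choose $\cY\supset\cD$, and $\cY$ is regular because $Y$ is.
The subscheme $V(\m_\Lambda)\subset\cY$ contains $\cD$ and has special fibre $F$.
Localise $\cR$ at the prime $\m_\Lambda\cR$ and apply Lemma \ref{l-split}.
\end{proof}

\subsection{Germs with generically curvilinear fibre}

\begin{prop}\label{p-double}
Let $(R,Y)$ be a split germ such that $F$ is generically curvilinear and $Y$ has
hypersurface singularities. Then $\mult R=2$ and $\edim R=n+1$.
\end{prop}

\begin{proof}
For each curve $C\subset F$, the sheaf $I_F\otimes\MO_C$ has rank $n-1$ and is
generated by $\m$. Choose general $x_1,\dots,x_{n-1}\in\m$. Then $A=R/(x)$ has
dimension one and $\mult A=\mult R$. The $x_i$ are independent in
$I_F\otimes k(y)$ if $y$ is the generic point of $C$, or one of the finitely many
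points where $I_F\otimes\MO_C$ is not free. At the other points they span a
subspace of codimension at most one, since square matrices of corank at least
two have codimension four.

The scheme $X=V(x)\subset Y$ equals $F$ at the generic points of $F$. Its other
components are therefore finite over $A$. So $X$ is lci of dimension one, with
$\omega_X\simeq\MO_X$ and $H^0(\MO_X)=A$. Let $\Gamma\subset X$ be the subscheme
linked to $F$. The ideals of $F$ and $\Gamma$ in $\MO_X$ satisfy
\[
I_F\cap I_\Gamma=0,\qquad I_\Gamma\simeq\omega_F,\qquad
I_F\simeq\m\MO_\Gamma\simeq\omega_\Gamma .
\]
Hence $F\cap\Gamma$ has length $\chi(\MO_F)-\chi(\omega_F)=2$.

We claim that $\m\MO_\Gamma$ is principal at each $y\in F\cap\Gamma$. Write
$\MO_{X,y}=O/\mathfrak a$ with $(O,\n)$ regular and $\mathfrak a\subset\n^2$.
Let $V_F,V_\Gamma\subset\n/\n^2$ be the images of the ideals of $F$ and $\Gamma$.
Their sum has codimension at most one.

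If $V_\Gamma=0$, then $F$ is regular at $y$. Its ideal in $\MO_{Y,y}$ then has at
most $n$ generators, and the claim follows from the choice of $x$.
Suppose that $V_\Gamma\neq0$. If $\dim V_F\ge2$, then $\mathfrak a$ contains two
products $a_1b,a_2b$ which are independent modulo $\n^3\supset\n\mathfrak a$.
They belong to a minimal generating set of $\mathfrak a$ but are not a regular
sequence, which is impossible. Thus $\dim V_F\le1$ and $\edim\MO_{\Gamma,y}\le2$.
So $\Gamma$ is Gorenstein at $y$, and the claim follows again.

Now $\Gamma$ is Cohen--Macaulay, finite over $A$, and isomorphic to $\Spec A$
away from $\m$. Therefore $\mult A$ is the length of $\MO_\Gamma/\m\MO_\Gamma$,
which is two. A Cohen--Macaulay local ring of multiplicity two has
$\edim=\dim+1$.
\end{proof}

\begin{prop}\label{p-edim}
Let $(R,Y)$ be a regular split germ such that $F$ is generically curvilinear.
Then $\edim\MO_{F,y}\le3$ for every closed point $y$.
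\end{prop}

\begin{proof}
Suppose that $\edim\MO_{F,y}\ge4$. Let $x_j$ generate $\m$. Base change to
$R^\sharp=R[X_{ij}]_{\m[X]}$, and put $t_i=\sum_jX_{ij}x_j$ for $1\le i\le n-2$.
Let $S=V(t)\subset Y\otimes R^\sharp$. Away from $F$ some $x_j$ is a unit, so $S$
is regular of codimension $n-2$ there. The same holds at the generic points of
$F$, since $F$ is generically curvilinear. Hence $S$ is a normal lci surface
with $\omega_S\simeq\MO_S$. By Remark \ref{r-basic}(2), it is birational over the
normal Gorenstein local ring $(A,\m_A)=R^\sharp/(t)$.

The $x_j$ span a subspace of dimension at most $n-4$ in the cotangent space at
$y$, and the $t_i$ span the same subspace. Writing $\m_y$ for the ideal of $y$
in $S$, we obtain
\[
\edim\MO_{S,y}\ge4,\qquad \m_A\MO_S\subset\m_y^2.
\]
Let $\pi:\widetilde S\to S$ be a resolution. On every model, let $K$ be the
divisor of a fixed generator of $\omega_A$. Put
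$\mathfrak j=\pi_*\MO_{\widetilde S}(K)\subset\MO_S$. Rational Gorenstein surface
singularities have $\edim\le3$ \cite{Lip69}, so $\mathfrak j\subset\m_y$.
On a resolution of $A$ we have $H^1(K+M)=0$ for nef $M$
\cite[Theorem 10.4]{Kol13}. Thus $H^1(S,\mathfrak j)=0$, and the local ring $A$
maps onto $\MO_S/\mathfrak j$. It follows that $\MO_S/\mathfrak j$ is supported
at $y$ and that $\m_y=\mathfrak j+\m_y^2$. Hence $\mathfrak j=\m_y$, and
\[
H^0(\widetilde S,K)=\m_A\subset H^0(S,\mathfrak j^2)\subset H^0(\widetilde S,2K).
\]
The two outer groups can be computed on the minimal resolution of $A$. There $K$
is nef and $K=-\Delta$ with $\Delta$ effective, and $\Delta\ne0$ because
$H^0(K)\ne A$. Since $H^1(2K)=0$, we have $H^0(K)/H^0(2K)=H^0(\MO_\Delta(K))$.
This is nonzero, as $\chi(\MO_\Delta(K))=-\Delta^2>0$. We have reached a
contradiction.
\end{proof}

\section{Multiple curves of genus zero}

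\subsection{A chain of thickenings}

\begin{nota}\label{n-chain}
Let $(R,Y)$ be a regular split germ with $F_{\rm red}=C\simeq\PP^1$. Let $\eta$
be the generic point of $C$, and put $\kappa=k(C)$. By Lemma \ref{l-basic}, we
can fix ideals
\[
\MO_Y=I_0\supset I_C=I_1\supset\dots\supset I_\ell=I_F
\]
such that $G_j=I_j/I_{j+1}$ is $\MO_C(-1)$ for $0<j<\ell$. Each $D_j=V(I_j)$ with
$j\geq 1$ is Cohen--Macaulay with $H^0(\MO_{D_j})=k$. The sheaves
\[
T_j=(I_j+I_1^2)/I_1^2\qquad(j\ge1)
\]
are vector bundles on $C$ with $H^1(T_j)=0$. Adjunction gives $\deg T_1=2$, so
$\deg T_2=3$ if $\ell\ge2$.

Suppose that $D_m$ is generically curvilinear. At $\eta$ there are regular
parameters $u,t_1,\dots,t_{n-2}$ with $I_j=(u^j,t_1,\dots,t_{n-2})$ for $j\le m$.
Inclusions into primary ideals can be checked at $\eta$. Hence the filtration of
$\MO_{D_m}$ is multiplicative, and $G_i\otimes G_j\to G_{i+j}$ is nonzero for
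$i+j<m$. For $2\le j<m$, the sheaf $T_j/T_{j+1}$ is a quotient of
$G_j/G_1G_{j-1}$, so it has length at most one.
\end{nota}

\begin{lem}\label{l-fail}
In Notation \ref{n-chain}, suppose that $F$ is not generically curvilinear.
Then there is $m\ge1$ such that $D_m$ is generically curvilinear,
$T_2,\dots,T_m$ are nef, and $I_m$ has a quotient
$Q=I_m/J\simeq\MO_C(-1)^{\oplus2}$.
\end{lem}

\begin{proof}
Let $m$ be maximal with the first two properties, so that $m<\ell$. We claim that
$D_{m+1}$ is generically curvilinear. This is clear for $m=1$. For $m\ge2$, the
map $I_m\cap I_1^2\to G_m$ is nonzero, since $G_m$ is not a quotient of $T_m$.
So $T_{m+1}=T_m$ at $\eta$, which proves the claim.

Hence $T_{m+1}$ is not nef, and it has a quotient $\MO_C(-1)$. Push out
\[
0\to I_{m+1}/I_1I_m\to I_m/I_1I_m\to G_m\to0
\]
along $I_{m+1}/I_1I_m\to T_{m+1}\to\MO_C(-1)$. The resulting extension splits.
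\end{proof}

\subsection{Weighted neighbourhoods}

\begin{prop}\label{p-volume}
In Lemma \ref{l-fail}, the scheme $D_m$ has a point of embedding dimension at
least four.
\end{prop}

\begin{proof}
Assume that $D_m$ has embedding dimension at most three everywhere.

\step{1}{Choice of a filtration.}
We define a subbundle $M\simeq\MO_C(-2)$ of $Q$ with $Q/M\simeq\MO_C$.
If $m=1$, take any such subbundle. If $m\ge2$, multiplication gives a map
$\MO_C(-2)\simeq G_1\otimes G_{m-1}\to Q$. Its cokernel modulo torsion is a
quotient of $T_m$, because $I_m\cap I_1^2=(u^m)+I_1I_m$ at $\eta$. As $T_m$ is
nef, the map is nonzero and its cokernel, which has degree zero, is $\MO_C$.
Let $M$ be its image. For $0<j<m$, the product $G_j\otimes G_{m-j}\to M$ is
nonzero, hence bijective.

Fix an isomorphism $Q/M=\MO_C$. We may choose the parameters at $\eta$ so that
$u^m$ spans $M_\eta$, $t_1$ maps to $1\in Q/M$, and $t_2,\dots,t_{n-2}\in J$.
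Give them the weights
\[
w(u)=1,\qquad w(t_1)=m,\qquad w(t_i)=m+1\quad(i\ge2).
\]
Let $\mathfrak v_e\subset\MO_Y$ be the $I_1$-primary ideal generated at $\eta$ by
the monomials of weight at least $e$, with $\mathfrak v_0=\MO_Y$. Then
$\mathfrak v_j=I_j$ for $j\le m$, and $\mathfrak v_{m+1}=J$. The sheaves
$\cG_e=\mathfrak v_e/\mathfrak v_{e+1}$ are vector bundles on $C$, and
$\bigoplus_e\cG_{e,\eta}=\kappa[u,t_1,\dots,t_{n-2}]$.

\step{2}{Local bases of $\cG_e$.}
We work in $\MO_{Y,y}$ for a closed point $y$. Choose $\tau_1\in I_m$ mapping to
$1\in Q/M$, and put $J'=J+(\tau_1)$. Then $I_m/J'\simeq M_y$, and
Lemma \ref{l-Gor} applies to $\MO_{Y,y}/J'$. So $J'$ is generated by a regular
sequence. As $J'/J$ is free over $\MO_{C,y}$ with basis $\tau_1$, we may take
this sequence to be $\tau_1,\dots,\tau_{n-1}$ with $\tau_i\in J$ for $i\ge2$.
Then $J=(\tau_2,\dots,\tau_{n-1})+I_1\tau_1$.

Put $u_0=1$. Let $u_j\in I_j$ lift a generator of $G_j$ for $0<j<m$, and let
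$u_m\in I_m$ lift a generator of $M$. Give $u_j$ the weight $j$, give $\tau_1$ the
weight $m$, and give the other $\tau_i$ the weight $m+1$. We claim that the
monomials $u_j\tau^\alpha$ of weight $e$ form a basis of $\cG_{e,y}$.

Let $\mathfrak a_e\subset\mathfrak v_e$ be generated by those of weight at least
$e$. We have $\mathfrak a_j=I_j$ for $j\le m$ and $\mathfrak a_{m+1}=J$. So
$I_1u_j\subset\mathfrak a_{j+1}$ for all $j$, and
$I_1\mathfrak a_e\subset\mathfrak a_{e+1}$ for all $e$. Thus
$\mathfrak a_e/\mathfrak a_{e+1}$ is generated over $\MO_{C,y}$ by the monomials
of weight $e$. Their number is the rank of $\cG_e$, because each power of $u$ is
uniquely $u^j(u^{m+1})^b$ with $0\le j\le m$. Comparing colengths at $\eta$, we
find that $\mathfrak a_e=\mathfrak v_e$ at $\eta$ and that these generators are
independent. Hence $\mathfrak a_e$ is primary, and the claim follows.

\step{3}{We have $\deg\cG_e\le0$.}
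In $\kappa[u,t]$, the initial forms of our elements are
\[
u_j=\phi_{j,y}u^j,\qquad \tau_1=t_1+c_yu^m,\qquad
(\tau_2,\dots,\tau_{n-1})\equiv(u^{m+1},t_2,\dots,t_{n-2})\,g_y \bmod\tau_1,
\]
with $\phi_{j,y}\in\kappa^\times$, $c_y\in\kappa$ and
$g_y\in{\rm GL}_{n-2}(\kappa)$. Compare the basis of Step 2 with the monomials
in $u,t$. The substitution $t_1\mapsto\tau_1$ is unipotent in each degree. After
it, the change of basis is block triangular for the powers of $\tau_1$, with
diagonal blocks $\phi_{j,y}\operatorname{Sym}^b(g_y)$. Its determinant is
therefore a monomial in the $\phi_{j,y}$ and $\det g_y$, with nonnegative
exponents which do not depend on $y$.

The sum over $y$ of the orders of these determinants is $-\deg\cG_e$. We have
$\sum_y\ord_y\phi_{j,y}\ge0$, since $G_0,\dots,G_{m-1}$ and $M$ have degree
$\le0$. At $\eta$, the ideal $J'$ is generated by
$\tau_1,u^{m+1},t_2,\dots,t_{n-2}$. So Lemma \ref{l-det} for $J'\subset I_1$
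shows that
\[
\det g_y\cdot(u\wedge t_1\wedge\dots\wedge t_{n-2})\otimes u^m
\]
generates $\det T_1\otimes M$ at $y$. This line bundle has degree $2-2=0$. Hence
$\sum_y\ord_y\det g_y=0$, and Step 3 follows.

\step{4}{Conclusion.}
By Step 3 and $H^1(\MO_Y/\mathfrak v_e)=0$,
\[
\operatorname{length}R/H^0(\mathfrak v_e)\le\chi(\MO_Y/\mathfrak v_e)
\le\sum_{i<e}\operatorname{rank}\cG_i=O(e^{n-1}).
\]
But $\mathfrak v_{(m+1)\ell j}\subset I_1^{\ell j}\subset I_F^j$.
Remark \ref{r-basic}(3) now gives $\operatorname{length}R/\m^j=O(j^{n-1})$,
contrary to $\dim R=n$.
\end{proof}

\subsection{Deformation through curves of genus one}

\begin{prop}\label{p-splitting}
In Notation \ref{n-chain}, suppose that $D=D_{r+1}$ is generically curvilinear
and that $T_{r+1}$ is nef. Suppose that $D_r$ has embedding dimension at most
three everywhere, and that $\edim\MO_{D,y}\ge4$ for some $y$. Then $D$ has a flat
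proper deformation $\cD$ over $k[[s]]$ whose geometric generic fibre
\begin{enumerate}
\item is not an irreducible scheme of generic length $r+1$, and
\item has a point of embedding dimension at least four.
\end{enumerate}
\end{prop}

\begin{proof}
The ideal $G_r\subset\MO_D$ is locally principal. Hence $\edim\MO_{D_r,y}=3$, which
forces $r\ge3$, and $G_r\not\subset\m_{D,y}^2$. In particular
$T_r\ne T_{r+1}$. So $d=\deg T_r$ is at least $1$. If $r=3$, then
$d\ge\deg T_2-1=2$.

\step{1}{Pinching.}
Choose a $k$-derivation $\partial:\MO_D\to k(y)$ with $\partial(G_r)\ne0$.
Define a projective one-dimensional scheme $E$ by $\MO_E=\ker\partial$. The
induced filtration $I_j^E$ of $\MO_E$ has quotients
\[
G_0,\ G_1,\ \dots,\ G_{r-1},\ G_r(-y)\simeq\MO_C(-2).
\]
The pairings into the last one are nonzero, hence bijective. By
Lemma \ref{l-Gor}, $E$ is lci, $I_r^E\subset(I_1^E)^2$, and $\edim\MO_{E,y}=3$.

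Embed $E$ in a projective space $\PP$ over $k$, with normal bundle $N$. There is
an exact sequence
\[
0\to\cK\to N^\vee|_C\to N^\vee_{C/\PP}\to T_1/T_r\to0,
\]
in which $\cK$ is a line bundle. Lemma \ref{l-det} gives
$\deg N^\vee|_C-\deg N^\vee_{C/\PP}=-2$, so $\deg\cK=-2+(2-d)=-d$. The kernel of
$N|_C\to\cK^\vee$ is generically a quotient of $N_{C/\PP}$, so its summands have
positive degree. The same is then true of $N|_C$.

\step{2}{A first-order deformation.}
Let $\m_y$ be the ideal of $y$ in $E$, and let $A_j$ be the image of
$\m_y^2\cap I_j^E$ in $I_j^E/I_{j+1}^E$. The colengths of the $A_j$ add up to
four. The colength is two for $j=0$, zero for $j=r$, and at most one otherwise.
Thus $\deg A_j\ge-2$ for all $j$, and $\deg A_j=-1$ for exactly $r-3$ indices
$j\in[1,r-1]$. It follows from Step 1 that $H^1((\m_y^2\cap I_j^E)N)=0$ and that
\[
H^0((\m_y^2\cap I_j^E)N)\to H^0(A_j\otimes\cK^\vee)
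\]
is surjective, for $0\le j\le r$.

Let $q$ be the largest power of $\operatorname{char}k$ dividing $r+1$, with $q=1$
in characteristic zero. There is an index $j\ne r+1-q$ with $\deg A_j+d\ge0$.
Indeed, the inequality holds for all indices if $r=3$, and for at least two
indices if $r\ge5$. If $r=4$, it holds for some $j\in[1,3]$, while
$r+1-q\in\{0,4\}$. Fix such a $j$, and choose
$\theta\in H^0((\m_y^2\cap I_j^E)N)$ with nonzero image in
$H^0(A_j\otimes\cK^\vee)$. By Lemma \ref{l-lift}, $\theta$ is the first-order term
of a flat deformation $\cE\subset\PP_{k[[s]]}$ containing the constant family
$V(\m_y^2)$.

\step{3}{The family $\cE$ satisfies {\rm(1)}.}
Write $\widehat\MO_{\PP,\eta}=\kappa[[u,t]]$ with $I_E=(u^{r+1},t)$. Then
$u^{r+1}$ spans $\cK_\eta$. Eliminating $t$, we get
\[
\widehat\MO_{\cE,\eta}=\kappa[[s]][u]/(g),\qquad
g\equiv u^{r+1}+s\nu(u)\bmod s^2,
\]
where $g$ is monic and $\nu=\theta(u^{r+1})$ has order $j$ in $u$.

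Suppose that (1) fails. After a finite extension $k[[s]]\subset k[[s']]$, the
special fibre of the reduced total space has length one at $\eta$. Then
\[
g=(u-\alpha)^{r+1}=(u^q-\alpha^q)^{(r+1)/q}
\]
for some $\alpha\in\kappa[[s']]$. The coefficient of $u^{r+1-q}$ shows that
$\alpha^q\in s\kappa[[s]]$. So $\nu\in\kappa u^{r+1-q}$, contrary to the choice
of $j$.

\step{4}{Undoing the pinching.}
We have $B=\widehat\MO_{\cE,y}=k[[s,x_1,x_2,x_3]]/(f_1,f_2)$ with $f_i\in(x)^2$,
where $I=(x)B$ is the ideal of the constant section $y$. Choose $f_3\in(x)$ such
that $s,f_1,f_2,f_3$ is a regular sequence. Write $f_i=\sum a_{ij}x_j$, with
$a_{1j},a_{2j}\in(x)$, and put $v=\det(a_{ij})/f_3$. Lemma \ref{l-det} gives
\[
B':=\Hom_B(I,B)=B\oplus k[[s]]v,
\]
and Cramer's rule gives $vI\subset I^2$. Hence $B'=\Hom_B(I,I)$ is a ring. So the
dual of the ideal sheaf of the section defines a finite $\cE$-scheme $\cD$. It is
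flat over $k[[s]]$ and equals $\cE$ off the section, so it satisfies (1).
The same computation modulo $s$ identifies its special fibre with
$\Spec\mathcal Hom(\m_y,\MO_E)$. This is $D$, because
$\MO_D\subset\mathcal Hom(\m_y,\MO_E)$ and both contain $\MO_E$ with colength one.

The algebra $B'/I^2$ is free over $k[[s]]$ with basis $1,x_1,x_2,x_3,v$, and
$vx_i=0$ in it. As $vI\subset I^2$, the element $v$ is integral over the ideal
$I$. So it is nilpotent in the rank two algebra $B'/I$, and $v^2\in I$. Write
$v^2\equiv\lambda\bmod I^2$ with $\lambda$ a linear form in $x$ over $k[[s]]$.
Since $v^2I\subset I^3$, the three quadrics $\lambda x_i$ lie in the span of the
quadratic parts of $f_1$ and $f_2$. Hence $\lambda=0$. So $\cD$ contains
$\Spec k[[s]][x,v]/(x,v)^2$, which proves (2).
\end{proof}

\subsection{Curvilinearity of the fibre}

\begin{thm}\label{t-curv}
The closed fibre $F$ of a split germ $(R,Y)$ is generically curvilinear.
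\end{thm}

\begin{proof}
We use induction on the sum $\mu$ of the lengths of $F$ at its generic points.
For each $\mu$ we treat reducible fibres first. By Proposition \ref{p-deform}(1),
we may assume that $Y$ is regular.

Suppose that $F$ is reducible, and fix a curve $C\subset F$. By
Lemma \ref{l-contract}, there is a morphism $g:Y\to Y'$ to a projective
$R$-scheme, with $g_*\MO_Y=\MO_{Y'}$, which contracts all curves of $F$ except
$C$. For $H$ very ample on $Y'$, the group $H^0(R^1g_*\MO_Y\otimes H)$ is a
quotient of $H^1(Y,g^*H)=0$. Hence $R^1g_*\MO_Y=0$. Over a closed point of $Y'$
with one-dimensional fibre, completion gives a regular split germ with smaller
$\mu$. By induction and Proposition \ref{p-double}, $Y'$ has hypersurface
singularities. Duality gives $\omega_{Y'}\simeq g_*\omega_Y\simeq\MO_{Y'}$, and
$g$ is an isomorphism at the generic point of $C$. So $(R,Y')$ is a split germ
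with smaller $\mu$, and $F$ is curvilinear at the generic point of $C$.

Suppose now that $F_{\rm red}=C$ and that $F$ is not generically curvilinear.
By Lemma \ref{l-fail} and Proposition \ref{p-volume}, some $r<m$ satisfies the
hypotheses of Proposition \ref{p-splitting}. Apply Proposition \ref{p-deform}(2)
to the resulting family $\cD$. We obtain the closed fibre $F'$ of a regular split
germ, containing the geometric generic fibre $D'$ of $\cD$.

Let $\sum\ell_iC_i$ be the cycle of $F'$. Each $C_i$ specialises to $d_iC$ with
$d_i\ge1$, and $\sum\ell_id_i\le\mu$. If $F'$ were irreducible with $\ell_1=\mu$,
then $d_1=1$, and $D'$ would be irreducible of generic length $r+1$.
This is excluded by Proposition \ref{p-splitting}(1). So $F'$ falls under a case
already treated, and it is generically curvilinear. Now
Proposition \ref{p-edim} contradicts Proposition \ref{p-splitting}(2).
\end{proof}

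\section{Results for excellent schemes}

\subsection{Vanishing and double points}\label{ss-van}

\begin{prop}\label{p-van}
Let $\psi:Y\to Z$ be a projective birational morphism of normal integral
excellent schemes with dualising complexes, satisfying $(\star)$. Then
$R^1\psi_*(\omega_Y\otimes M)=0$ for every $\psi$-nef invertible sheaf $M$.
\end{prop}

\begin{proof}
We may assume that $Z=\Spec R$, with $R$ complete local of dimension $n$, and
that the closed fibre $F$ has dimension one.

Suppose that the residue characteristic is zero, and take a resolution
$\pi:W\to Y$. As $\pi^*M$ is nef and big over $R$, Kawamata--Viehweg vanishing
\cite[Theorem A]{Mur} gives $H^1(W,\omega_W\otimes\pi^*M)=0$. Hence
$H^1(Y,\pi_*\omega_W\otimes M)=0$. By $(\star)$, the support of
$\omega_Y/\pi_*\omega_W$ is finite over $R$, and the assertion follows.

In positive residue characteristic we use Bhatt's theorem
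\cite{Bha20}, \cite[Corollary 3.7]{BMP23}: if $\overline Y$ is the absolute
integral closure of $Y$ and $A$ is an ample invertible sheaf on a finite cover of
$Y$, then $H^i_F(\overline Y,A^{-1})=0$ for $i<n$.

By duality, we must exclude a nonzero class $\xi\in H^{n-1}_F(Y,M^{-1})$. Since
$Y$ is Cohen--Macaulay, there is a generic point $\eta$ of $F$ at which its germ
$\xi_\eta\in H^{n-1}_\n(S)$ is nonzero, where $(S,\n)=\MO_{Y,\eta}$. Choose an
effective Cartier divisor $E$ with $-E$ ample, a local equation $e\in S$ of $E$,
and $a$ with $e\notin\n^a$. On a finite cover, $E/a$ is Cartier and $M(-E/a)$ is
ample. By Bhatt's theorem, $e^{1/a}\xi_\eta=0$ in $H^{n-1}_\n(S')$ for some finite
extension domain $S'$ of $S$.

As $S$ is regular, the existence of big Cohen--Macaulay algebras
\cite{HH92,And18} gives an $S'$-algebra $B$ which is faithfully flat over $S$.
The annihilator of $\xi_\eta\otimes1\in H_\n^{n-1}(S)\otimes_SB$ is
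$\operatorname{Ann}(\xi_\eta)B\subset\n B$. Hence $e^{1/a}\in\n B$ and
$e\in\n^aB\cap S=\n^a$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-double}]
Proposition \ref{p-van} with $M=\omega_Y^{-1}$ gives $R^1\psi_*\MO_Y=0$. Near a
point with finite fibre, $\psi$ is an isomorphism. At any other point we obtain a
germ, which we may assume to be split by Lemma \ref{l-split}. The last assertion
follows from Theorem \ref{t-curv} and Proposition \ref{p-double}. The same
results show that $\cR$ in Proposition \ref{p-deform}(1) is a hypersurface, so
$R=\cR/s$ is a complete intersection.
\end{proof}

\subsection{Flops}\label{ss-flop}

Let $X$ be projective over a noetherian ring $R$, with fibres of dimension at
most one and $R\Gamma(\MO_X)=R$. Call a vector bundle $\cN$ on $X$
\emph{admissible} if $H^1(\cN)=0$, $\cN^\vee$ is globally generated, and
$\det\cN^\vee$ is ample. For example, let $\mathcal V$ be a globally generated
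bundle with ample determinant, and let $R^a\to H^0(\mathcal V)$ be surjective.
Then the kernel of $\MO_X^a\to\mathcal V$ is admissible. We need two results of
Van den Bergh about an admissible $\cN$
\cite[Propositions 3.2.6, 3.2.7, 3.3.1 and Corollary 3.2.8]{VdB04}.
\begin{enumerate}
\item[(T1)] Every admissible bundle is a direct summand of some
$(\MO_X\oplus\cN)^{a}$.
\item[(T2)] Let $\cT$ be $\MO_X\oplus\cN$ or its dual. Then $\cT$ has no higher
self-extensions, and $D^b(X)\simeq D^b(\operatorname{mod}\End\cT)$. Over a
non-affine base, the equivalence holds for a locally admissible $\cN$, with the
direct image of $\mathcal End\,\cT$ in place of $\End\cT$.
\end{enumerate}

\begin{prop}\label{p-local}
Let $(R,Y)$ be a split germ and let $L$ be very ample on $Y$. Assume that the
locus $\Sigma\subset\Spec R$ of one-dimensional fibres has codimension at least
three, and let $U$ be its complement. Then there is a projective lci $R$-scheme
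$Y^+$ with the following properties.
\begin{enumerate}
\item $R\Gamma(\MO_{Y^+})=R$. The morphism $Y^+\to\Spec R$ is an isomorphism over
$U$ and has one-dimensional fibres over $\Sigma$. The complement of $U$ in $Y^+$
has codimension at least two.
\item $L^{-1}|_U$ extends to a very ample sheaf $L^+$ on $Y^+$.
\item If $\cN$ is admissible on $Y$ and $\det\cN\simeq L^{-1}$, then
$\cN^\vee|_U$ extends to an admissible bundle on $Y^+$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $(\cR,\cY)$ and $s$ from Proposition \ref{p-deform}(1), and write $L$ also
for the extension to $\cY$. The locus of one-dimensional fibres in $\Spec\cR$
meets $V(s)$ in $\Sigma$, so it has codimension at least three. Let $\mathcal U$
be its complement. We view $\mathcal U$ as an open subset of $\cY$, whose
complement has codimension at least two.

\step{1}{An involution of $\cR$.}
Put $\cR_0=\cR/p$ if $\operatorname{char}k=p>0$, and $\cR_0=\cR$ otherwise.
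By Theorem \ref{t-curv} and Proposition \ref{p-double}, $\cR_0$ is
Cohen--Macaulay of multiplicity two. Lift a minimal reduction of its maximal
ideal to elements $z_i\in\cR$. Then $\cR$ is free of rank two over the power
series ring $A=V[[z]]$, where $V=W(k)$ or $V=k$ respectively. Let
$\iota(x)=\operatorname{Tr}_{\cR/A}(x)-x$. This is an $A$-algebra automorphism
with $\iota^2=1$. The kernel of $\cR\otimes_A\cR\to\cR$ is the graph bimodule of
$\iota$. So every $\cR$-module $M$ lies in an exact sequence
\begin{equation}\label{e-syz}
0\to\iota^*M\to\cR\otimes_AM\to M\to0.
\end{equation}
Let $\cY^+$ be the scheme $\cY$ with its structure morphism composed with $\iota$.

\step{2}{Matching of bundles.}
Choose an admissible $\cN_0$ on $\cY$ with determinant $L^{-1}$, and put
$M=H^0(\cN_0^\vee)$. By duality, $R\Hom_{\cR}(M,\cR)=R\Gamma(\cN_0)$, which lies
in degree zero. So $M$ is maximal Cohen--Macaulay, hence free over $A$. The bundle
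\[
\cN_1=\ker(\MO_{\cY}\otimes_AM\to\cN_0^\vee)
\]
is admissible with determinant $L^{-1}$, and $H^0(\cN_1)=\iota^*M$ by
\eqref{e-syz}. Let $\cN_0^+$ and $L^+$ be the sheaves $\cN_0$ and $L$, viewed on
$\cY^+$. Over $\mathcal U\cap\iota\mathcal U$ we have $\cN_1^\vee\simeq\cN_0^+$,
and taking determinants gives $L^{-1}\simeq L^+$ there.

The complement of this open set in $\cY^+$ has codimension at least two. So over
all of $\mathcal U$, the ample sheaf $L^+$ is pulled back from $\mathcal U$.
Therefore $\cY^+$ is finite over $\mathcal U$. This means that
$\mathcal U\subset\iota\mathcal U$, and hence $\mathcal U=\iota\mathcal U$.

\step{3}{Restriction.}
Let $Y^+=V(s)\subset\cY^+$. It is the union of $U$ and a closed subset of
dimension at most $n-2$. As $\cY^+$ is regular, $s$ is a regular sequence on it.
So $Y^+$ is lci, and (1) and (2) hold. Admissible bundles restrict to admissible
bundles, so (3) holds for $\cN_1|_Y$.

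By (T1), any $\cN$ as in (3) is the image of an idempotent endomorphism of
$(\MO_Y\oplus\cN_1|_Y)^a$. The dual idempotent extends from $U$ to $Y^+$, since
$Y^+$ is Cohen--Macaulay. Its image extends $\cN^\vee|_U$ and has determinant
$(L^+)^{-1}$, so it is admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-flop}]
We may replace $L$ by a $\psi$-very ample power. Let $\Sigma\subset Z$ be the
locus of one-dimensional fibres. It has codimension at least three, as $\psi$ is
small. Let $j:U\to Z$ be its complement. By Theorem \ref{main-double} and
Lemma \ref{l-split}, each $P\in\Sigma$ admits a faithfully flat map
$\MO_{Z,P}\to R'$ after which Proposition \ref{p-local} applies. Denote the
resulting scheme by $Y'^+$.

We prove (1). The formation of
\[
\mathcal A=\bigoplus_{i\ge0}j_*(L^{-i}|_U)
\]
commutes with flat base change. So
$\mathcal A\otimes R'=\bigoplus_i H^0(Y'^+,(L^+)^i)$. This algebra is generated in
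degree one: the kernel $\cN$ of a map $\MO^a\to L^+$ which is surjective on
sections satisfies $H^1(\cN\otimes(L^+)^i)=0$ for $i\ge0$. Thus $\mathcal A$ is
generated by the coherent sheaf $\mathcal A_1$. Put $Y^+=\Proj\mathcal A$. Then
$Y^+\times_Z\Spec R'=Y'^+$. By flat descent, $Y^+$ is lci and $\psi^+:Y^+\to Z$ is
small with fibres of dimension at most one. By Serre's criterion $Y^+$ is normal,
so it is the flop.

We prove (4). Choose a surjection $\mathcal V\to\psi_*L$ from a vector bundle, and
put $\cN=\ker(\psi^*\mathcal V\to L)$. Let $\cN^+$ be the direct image of
$\cN^\vee|_U$ on $Y^+$. Locally over $Z$, the bundle $\cN$ is admissible with
determinant $L^{-1}$. By Proposition \ref{p-local}(3) and faithful flatness,
$\cN^+$ is a locally admissible vector bundle. Put $\cT=\MO_Y\oplus\cN$ and
$\cT^+=\MO_{Y^+}\oplus(\cN^+)^\vee$. They agree on $U$, so
\begin{equation}\label{e-end}
\psi_*\mathcal End\,\cT\simeq\psi^+_*\mathcal End\,\cT^+ .
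\end{equation}
Now (T2) gives (4).

For (2), we may assume that $Z$ is affine. A scheme $X$ is regular if and only if,
for all $G,G'\in D^b(X)$, we have $\Hom(G,G'[i])=0$ for $i\gg0$. To see the
``if'' part, take the residue fields of closed points. So (2) follows from (4).

For (3), localise $Z$ at a point $P\in\Sigma$, and let $b\in B$ be its image.
Since $Y$ is flat over $B$ and regular at some point above $b$, the ring
$\MO_{B,b}$ is regular. Both $Y_b$ and $Y^+_b$ have dimension
$\max(\dim Z_b,\dim\Sigma_b+1)$. As $Y^+$ is Cohen--Macaulay, it is therefore flat
over $\MO_{B,b}$. Let $\kappa$ be a finite extension of $k(b)$. By base change,
(T2) applies to the restrictions of $\cT$ and $\cT^+$ to $Y_\kappa$ and
$Y^+_\kappa$. Their endomorphism rings are obtained from \eqref{e-end} by
tensoring with $\kappa$. Hence $D^b(Y_\kappa)\simeq D^b(Y^+_\kappa)$, and
$Y^+_\kappa$ is regular. Thus $Y^+$ is smooth over $B$ at the points above $P$.
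\end{proof}

\subsection{Minimal regular models}\label{ss-minimal}

\begin{proof}[Proof of Theorem \ref{main-minimal}]
\mbox{}

\step{1}{Contractions.}
By generic flatness and noetherian induction on $B$, the numerical classes of the
curves in the fibres lie on finitely many rays. So they span a rational
polyhedral cone. Let $\rho$ be an extremal ray with $K_Y\cdot\rho\le0$ which does
not contain the class of the generic fibre, if that is a curve. Let $M$ be a nef
invertible sheaf vanishing exactly on $\rho$. We claim that $M$ is semiample over
$B$ and defines a birational morphism.

This can be checked on each component of the base change to
$\widehat\MO_{B,b}$. There Lemma \ref{l-contract} gives a contraction $g$ of the
$M$-trivial curves in the closed fibre. By specialisation, $g$ contracts exactly
the $M$-trivial curves in every fibre, so it is birational. By
Proposition \ref{p-van}, $R^1g_*\MO=0$. Then $g$-nef invertible sheaves are
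$g$-generated \cite[Theorem 12.1]{Lip69}. Applying this to $M^{\pm1}$, we see that
$M$ descends along $g$. The descended sheaf has positive degree on each curve of
the closed fibre, so it is ample. This proves the claim.

\step{2}{Proof of {\rm(1)}.}
If $K_Y$ is not nef, Step 1 contracts a $K_Y$-negative extremal ray, say by
$Y\to Z$. By induction on the Picard number, it suffices to show that $Z$ is
regular. By Lemma \ref{l-split}, we may replace $Z$ by $\Spec R$, with $R$ complete
of dimension $n$, algebraically closed residue field, and one-dimensional closed
fibre $F$. Proposition \ref{p-van} gives
\[
0\le\chi(\omega_Y|_F)=1+K_Y\cdot F.
\]
So $F\simeq\PP^1$ and $K_Y\cdot F=-1$. The globally generated bundle $I_F/I_F^2$
has degree one, so it is $\MO(1)\oplus\MO^{n-2}$. Since $H^1(I_F^j)=0$, the graded
ring of $R$ for the filtration $H^0(I_F^j)$ is
$\bigoplus_jH^0(\operatorname{Sym}^j(I_F/I_F^2))$. It is generated by $n$ elements
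of degree one. By Remark \ref{r-basic}(3), their lifts generate $\m$. Hence $R$ is
regular.

\step{3}{Proof of {\rm(2)}.}
We may assume that $K_Y$ is nef. Let $Y'$ be a minimal model. By the negativity
lemma, $Y$ and $Y'$ are isomorphic in codimension one. Let $H$ be the strict
transform on $Y$ of a relatively very ample divisor on $Y'$. Its relative base
ideal $\mathfrak b$ vanishes in codimension at least two. Put
\[
\delta(Y)=\sum_{x}\ord_x\mathfrak b\in\mathbb Z_{\ge0},
\]
where $x$ runs over the points of codimension two.

Suppose that an extremal ray satisfies $K_Y\cdot\rho=0>H\cdot\rho$. Its curves lie
in $V(\mathfrak b)$, so Step 1 gives a flopping contraction $Y\to Z$. By
Theorem \ref{main-flop}, its flop $Y^+$ with respect to $-H$ exists and is regular.
The divisor $K_{Y^+}$ is nef, as it is pulled back from $Z$. The locus $\Sigma$ is
finite over $B$, so the fibres of $Y^+\to B$ have dimension at most one.

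We show that $\delta(Y^+)<\delta(Y)$. On a regular scheme, the valuations $\ord_x$
are exactly the divisors of discrepancy one. So they are the same for $Y$ and
$Y^+$. Let $W$ be the normalised graph, with projections $\pi$ and $\pi^+$, and put
$G=\pi^*H-(\pi^+)^*H^+$. Then $G$ is nonzero and exceptional, and $-G$ is
$\pi$-ample. So $G$ is effective and contains every positive-dimensional fibre of
$\pi$. Moreover $\mathfrak b\MO_W=\mathfrak b^+\MO_W(-G)$. The fibres of $\pi$ have
dimension at most one, so $\pi(G)$ contains a point $x$ of codimension two. For it
$\ord_xG>0$, which gives the inequality.

After finitely many flops, $H$ is therefore nonnegative on all $K_Y$-trivial
extremal rays. Then $H+aK_Y$ is nef for $a\gg0$, and its strict transform on $Y'$ is
ample. By the negativity lemma, $Y\dashrightarrow Y'$ is a morphism. It is small
and $Y'$ is $\mathbb Q$-factorial, so it is an isomorphism. The derived equivalence
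follows from Theorem \ref{main-flop}(4).
\end{proof}

\subsection{Examples}

\begin{ex}\label{e-toric}
This well-known example goes back to Matsuki. Let $\mathbb G_m$ act on
$\mathbb A^5_{\mathbb C}$ with weights $(1,1,1,-1,-2)$. The two geometric quotients
are flops of each other. One is smooth and has the fibre $\PP^2$. The other has a
one-dimensional fibre and a single singular point $\frac12(1,1,1,1)$, which is
Gorenstein but not lci. Read in the two directions, this shows that the bound on
the fibres in $(\star)$ is needed, and that ``lci'' cannot be weakened to
``Gorenstein''.
\end{ex}

\begin{ex}\label{e-sing}
Let $Z$ be the affine cone over the Segre embedding of $(\PP^1_{\mathbb C})^3$.
The projection to the first factor gives a flopping contraction $Y\to Z$, where $Y$
is a bundle of three-dimensional quadric cones over $\PP^1$. So $Y$ has hypersurface
singularities, but it is singular along the contracted curve. Its flop is the total
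space of $\MO(-1,-1)^{\oplus2}$ over $\PP^1\times\PP^1$, which is smooth and has a
two-dimensional fibre. Thus the last condition in $(\star)$ is needed.
\end{ex}

\begin{ex}\label{e-mixed}
Let $\mathbb G_m$ act with weights $(1,1,-1,-1)$ on
\[
\Spec\mathbb Z_p[z_0,z_1,w_0,w_1]/(p-z_0^2w_0w_1).
\]
The quotients $Y$ of $\{z\ne0\}$ and $Y^+$ of $\{w\neq0\}$ are regular threefolds,
and they are flops of each other. The divisor $\{p=0\}$ is reduced at the generic
point of the flopping curve $\{w=0\}\subset Y$. It is not reduced at the generic
point of the flopped curve $\{z=0\}\subset Y^+$. So the formal neighbourhoods of the
two curves are not isomorphic.
\end{ex}

\end{document}
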